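\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Karea}{\operatorname{K-area}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Dirac Operators and Bundles of Small Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a stably nontrivial vector bundle of bounded curvature on the round $n$-sphere has rank exponential in $n$, and that every positive exponential rate suffices. The same holds for Lipschitz matrix-valued maps. The main tool is a Khintchine inequality in operator norm for Clifford generators with $r \times r$ matrix coefficients, whose constant has order $\sqrt{\log r}$. It gives a form of Lichnerowicz's vanishing theorem that depends on the rank of the twisting bundle. We also deduce that $\hat{A}(M,TM)=0$ for closed $\delta$-pinched spin $n$-manifolds with $\delta \geq C\sqrt{(\log n)/n}$, and that the standard polynomial is an approximate identity for $r \times r$ matrices in degree $O(\log r)$.
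\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Recall how Atiyah, Bott and Shapiro \cite{ABS} describe the $K$-theory of spheres. If $\gamma_0, \dots, \gamma_n$ are anticommuting self-adjoint unitary matrices, real or complex, then $u(x) = \sum x_j \gamma_j$ satisfies $u(x)^2 = |x|^2$. The $+1$-eigenspaces of $u$ form a vector bundle over the unit sphere $S^n$, and such bundles generate the reduced $K$-theory. The map $u$ is $1$-Lipschitz and the bundle has curvature of norm $1/2$, whatever the dimension. Estimates of this kind drive the applications of the Dirac operator to scalar curvature \cite{GL, Llarull}. On the other hand the bundle has rank at least $2^{n/2-1}$, although for even $n$ the generator of $\widetilde{K}(S^n)$ can be represented in rank $n/2$. Is the exponential rank forced by the estimates, or only by the linearity of $u$?

The question can be put in terms of Gromov's $K$-area \cite{Gromov}. For a bundle with a metric connection, let $\|R\|$ be the supremum of the operator norms of the curvatures $R(v,w)$ over orthonormal pairs $v,w$. For even $n$, set
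\[ \Karea_r(S^n) = \sup \|R\|^{-1}, \]
where the supremum is over stably nontrivial complex bundles of rank at most $r$, and is zero if there are none. Without the condition on the rank this is the $K$-area of $S^n$, which equals $2$. The upper bound comes from the Lichnerowicz formula, whose curvature term is estimated one summand at a time. That estimate does not see the rank, and neither does the related eigenvalue estimate of Vafa and Witten \cite{VW}. Dimension bounds for approximate Clifford modules, such as Slofstra's \cite{Slofstra}, require the Clifford relations to hold up to a small error. We know of no earlier superlinear lower bound for the rank that assumes only a bound on the curvature or on the Lipschitz constant.

In this paper we answer the question. A stably nontrivial real or complex bundle of rank $r$ on $S^n$ satisfies
\[ r \geq \frac{1}{\sqrt{2}} \exp\left( \frac{n-1}{16 \|R\|^2} \right). \]
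In the other direction, for each $\delta > 0$ the generator of $\widetilde{K}(S^n)$ has a representative of rank $O(e^{\delta n})$ whose curvature is bounded in terms of $\delta$ alone. Thus $\Karea_r(S^n)$ stays away from zero exactly when $r$ grows at least exponentially with $n$.

Section 2 contains the inequality behind these results. For self-adjoint $r \times r$ matrices $A_j$ it reads
\[ \Big\| \sum_j \gamma_j \otimes A_j \Big\| \leq 2 \sqrt{\log(\sqrt{2}\, r)} \; \Big\| \sum_j A_j^2 \Big\|^{1/2}. \]
With random signs in place of the $\gamma_j$, a bound of this shape holds on average, by the noncommutative Khintchine inequality \cite{LPP, Buchholz}, and it fails for the worst choice of signs. For Clifford generators the moment method pays for the dimension of the spinor space, and gives only a constant of order $\sqrt{n}$. We avoid that cost by a partial transposition, as one does in estimating entanglement \cite{Tomiyama, VidalWerner}. On the Clifford algebra, transposition is given by the fermionic Mehler formula (see \cite{CL}) at an imaginary parameter, in the spirit of Beckner \cite{Beckner}. It turns a real exponential into a unitary one, up to a Gaussian error.

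In section 3 we apply the inequality to twisted Dirac operators. The tangent bundle has very small rank on the scale just described, and so we obtain a vanishing theorem for pinched manifolds. For fixed $\delta > 0$, the number of leading coefficients of the Witten genus and of the elliptic genus that must vanish on a $\delta$-pinched spin $n$-manifold is at least of order $\sqrt{n/\log n}$. Such vanishing is predicted by conjectures of Stolz \cite{Stolz} and Dessai \cite{Dessai, Dessai2}. Earlier results of this type assume symmetry \cite{Dessai} or conditions on the eigenvalues of the curvature operator \cite{BG}.

In section 4 we treat spheres. Besides bundles of bounded curvature, we consider Lipschitz maps and polynomial matrices of bounded degree.

Our question has an algebraic counterpart, the conjecture of Buchweitz, Greuel and Schreyer \cite{BGS} that no nontrivial matrix factorization of an isolated hypersurface singularity is smaller than a Clifford module; see \cite{Erman, BW}. We do not prove that conjecture. Our bound for polynomial matrices requires a nonzero topological class and depends on a condition number. We also do not prove the conjectures of Stolz and Dessai, which would need a number of vanishing coefficients linear in $n$.

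Throughout, matrices carry the operator norm, spheres carry the round metric of radius one, and logarithms are natural. We write $M_r$ for the complex $r \times r$ matrices, and we abbreviate
\[ \ell(r) = \log(\sqrt{2}\, r). \]

\section{A Khintchine inequality for Clifford generators}

This section is devoted to the following inequality.

\begin{thm}
\label{thm:khintchine}
Let $\gamma_1, \dots, \gamma_n$ be anticommuting self-adjoint unitary operators on a Hilbert space. Let $A_1, \dots, A_n \in M_r$ be self-adjoint, and put $\sigma = \| \sum_j A_j^2 \|^{1/2}$. Then
\[ \Big\| \sum_{j=1}^n \gamma_j \otimes A_j \Big\| \leq 2 \sigma \sqrt{\ell(r)}. \]
\end{thm}

\begin{rem}
\label{rem:sharp}
Take $n = 2k$ and $r = 2^k$, and let the $A_j$ be Clifford generators as well. The operators $\gamma_j \otimes A_j$ are then commuting involutions with a common fixed vector, so the left side is $2k$. The right side is $2k\sqrt{(2 + 1/k)\log 2}$. Hence the order $\sqrt{\log r}$ is correct, and the constant $2$ is within a factor $\sqrt{2 \log 2} < 1.18$ of the best possible.
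\end{rem}

Let $\Cl_n$ be the complex Clifford algebra with self-adjoint generators $\gamma_1, \dots, \gamma_n$ and relations $\gamma_j \gamma_k + \gamma_k \gamma_j = 2\delta_{jk}$. It is a finite-dimensional $C^*$-algebra, with a basis consisting of the ordered monomials $\gamma_J$ for $J \subset \{1, \dots, n\}$. Representations of $C^*$-algebras are contractive, so it suffices to estimate
\[ T = \sum_j \gamma_j \otimes A_j \in \Cl_n \otimes M_r. \]

\begin{defn}
For $z \in \CC$, let $\Gamma_z$ be the linear endomorphism of $\Cl_n \otimes M_r$ given by
\[ \Gamma_z(\gamma_J \otimes A) = z^{|J|} \gamma_J \otimes A. \]
Thus $\alpha = \Gamma_{-1}$ is the grading automorphism. Let $\tau : \Cl_n \to \CC$ be the tracial state that takes the coefficient of $\gamma_\emptyset = 1$.
\end{defn}

The size $r$ enters the proof only through the next lemma.

\begin{lem}
\label{lem:transpose}
For every $X \in \Cl_n \otimes M_r$ we have
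\[ \|X\| \leq \sqrt{2}\, r \, \max \big( \|\Gamma_i X\|, \|\Gamma_{-i} X\| \big). \]
\end{lem}

\begin{proof}
Let $t$ be transposition on $M_r$, and let $E_{ab}$ be the matrix units. For $Y \in \Cl_n \otimes M_r$ we have
\[ (\id \otimes t) Y = \sum_{a,b} (1 \otimes E_{ab}) \, Y \, (1 \otimes E_{ab}). \]
Since $\sum E_{ab} E_{ab}^* = \sum E_{ab}^* E_{ab} = r$, the Cauchy--Schwarz inequality gives Tomiyama's bound $\|(\id \otimes t) Y\| \leq r \|Y\|$ \cite{Tomiyama}.

Let $\rho$ be the linear anti-automorphism of $\Cl_n$ that fixes each $\gamma_j$. Then $\rho \otimes t$ is an anti-automorphism of $\Cl_n \otimes M_r$ that commutes with adjoints, so it is an isometry. Therefore
\[ \|X\| = \|(\id \otimes t)(\rho \otimes \id) X\| \leq r \, \|(\rho \otimes \id) X\|. \]
On monomials of degree $k$, the map $\rho$ is multiplication by
\[ (-1)^{k(k-1)/2} = \frac{1-i}{2} \, i^k + \frac{1+i}{2} \, (-i)^k. \]
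So $\rho \otimes \id = \frac{1-i}{2} \Gamma_i + \frac{1+i}{2} \Gamma_{-i}$, and the lemma follows.
\end{proof}

To compute $\Gamma_z$ we double the generators. Regard $\Cl_n$ as a subalgebra of $\Cl_{2n}$, call the new generators $\gamma'_1, \dots, \gamma'_n$, and put $T' = \sum_j \gamma'_j \otimes A_j$. Let
\[ \EE : \Cl_{2n} \otimes M_r \to \Cl_n \otimes M_r \]
be the projection that kills each basis monomial containing a primed generator.

\begin{lem}[Mehler's formula]
\label{lem:mehler}
If $z, w \in \CC$ satisfy $z^2 + w^2 = 1$, then for all $s \in \RR$,
\[ \Gamma_z (e^{sT}) = \EE \, e^{s(zT + wT')}. \]
\end{lem}

\begin{proof}
The elements $z\gamma_j + w\gamma'_j$ satisfy the Clifford relations. They therefore define an algebra homomorphism $\varphi : \Cl_n \otimes M_r \to \Cl_{2n} \otimes M_r$ which is the identity on $M_r$. It need not preserve adjoints. The indices in a monomial $\gamma_J$ are distinct, so $\EE$ kills every term in the expansion of $\varphi(\gamma_J)$ except $z^{|J|} \gamma_J$. Thus $\EE \varphi = \Gamma_z$. Finally, $\varphi(e^{sT}) = e^{s \varphi(T)} = e^{s(zT + wT')}$.
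\end{proof}

We will expand the right side over pairings. The next estimate is an operator norm version of the one used by Buchholz \cite{Buchholz}. If $\pi$ is a partition of $\{1, \dots, k\}$ into pairs, we write $j \sim \pi$ when the sequence $(j_1, \dots, j_k) \in \{1, \dots, n\}^k$ is constant on each pair.

\begin{lem}
\label{lem:pairing}
Let $V_0, \dots, V_k$ be contractions on a Hilbert space $H$, and let $A_1, \dots, A_n$ be self-adjoint operators on $H$ with $\sum_j A_j^2 \leq \sigma^2$. Then for every pairing $\pi$,
\[ \Big\| \sum_{j \sim \pi} V_0 A_{j_1} V_1 A_{j_2} \cdots A_{j_k} V_k \Big\| \leq \sigma^k. \]
\end{lem}

\begin{proof}
For $0 \leq m \leq k$, let $O_m$ be the set of pairs $\{a < b\}$ of $\pi$ with $a \leq m < b$. Let $H_m$ be the Hilbert space of $H$-valued functions on the finite set $\{1, \dots, n\}^{O_m}$. In particular $H_0 = H_k = H$.

We define $C_m : H_m \to H_{m-1}$ as follows. If $m$ is the larger element of its pair, then $O_{m-1}$ is $O_m$ with that pair added, and we set
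\[ (C_m \xi)(\mathbf{j}, j) = A_j \, \xi(\mathbf{j}). \]
If $m$ is the smaller element of its pair, then $O_m$ is $O_{m-1}$ with that pair added, and we set
\[ (C_m \xi)(\mathbf{j}) = \sum_j A_j \, \xi(\mathbf{j}, j). \]
An operator of the first kind has norm at most $\sigma$, and one of the second kind is the adjoint of one of the first kind. The sum in the statement equals $V_0 C_1 V_1 C_2 \cdots C_k V_k$, with $V_m$ acting pointwise on $H_m$.
\end{proof}

\begin{prop}
\label{prop:gaussian}
For $s \geq 0$ we have $\| \Gamma_{\pm i} (e^{sT}) \| \leq e^{\sigma^2 s^2}$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:mehler} with $z = \pm i$ and $w = \sqrt{2}$, and expand in powers of $T'$ by the Dyson series:
\[ \Gamma_{\pm i}(e^{sT}) = \sum_{k \geq 0} 2^{k/2} \int_{s_0 + \dots + s_k = s} \EE \big( U_0 T' U_1 T' \cdots T' U_k \big). \]
Here $U_m = e^{\pm i s_m T}$, and the integral is over a simplex of volume $s^k/k!$. The point is that each $U_m$ is unitary, however large $T$ may be.

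For $U \in \Cl_n \otimes M_r$ we have $\gamma'_j U = \alpha(U) \gamma'_j$. Move all the primed generators to the right, and put $V_m = \alpha^m(U_m)$, which is again unitary. Writing $A_j$ for $1 \otimes A_j$, we obtain
\[ \EE \big( U_0 T' U_1 \cdots T' U_k \big) = \sum_{j_1, \dots, j_k} \tau(\gamma_{j_1} \cdots \gamma_{j_k}) \, V_0 A_{j_1} V_1 \cdots A_{j_k} V_k. \]
The trace vanishes for odd $k$. For $k = 2m$ it is given by Wick's formula
\[ \tau(\gamma_{j_1} \cdots \gamma_{j_k}) = \sum_{\pi \, : \, j \sim \pi} \sgn(\pi), \]
where $\sgn(\pi) = \pm 1$ depends only on the pairing $\pi$. (This follows by induction, on moving the first generator to the end and using that $\tau$ is a trace.) There are $(2m)!/(2^m m!)$ pairings, and by Lemma~\ref{lem:pairing} each contributes an operator of norm at most $\sigma^{2m}$. Hence
\[ \| \Gamma_{\pm i}(e^{sT}) \| \leq \sum_{m \geq 0} 2^m \cdot \frac{s^{2m}}{(2m)!} \cdot \frac{(2m)!}{2^m m!} \, \sigma^{2m} = e^{\sigma^2 s^2}. \qedhere \]
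\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:khintchine}]
We may assume $\sigma > 0$. The element $T$ is self-adjoint, and its spectrum is symmetric because $\alpha(T) = -T$. Lemma~\ref{lem:transpose} and Proposition~\ref{prop:gaussian} give
\[ e^{s \|T\|} = \| e^{sT} \| \leq \sqrt{2}\, r \, e^{\sigma^2 s^2} \qquad (s \geq 0). \]
At $s = \|T\|/(2\sigma^2)$ this says $\|T\|^2 \leq 4 \sigma^2 \ell(r)$.
\end{proof}

We record one algebraic consequence. By the theorem of Amitsur and Levitzki \cite{AL}, the standard polynomial vanishes on $M_r$ from degree $2r$ on, and not before. It becomes small much sooner.

\begin{cor}
\label{cor:AL}
If $A_1, \dots, A_n \in M_r$ have norm at most one, then
\[ \Big\| \frac{1}{n!} \sum_{\beta \in S_n} \sgn(\beta) \, A_{\beta(1)} \cdots A_{\beta(n)} \Big\| \leq \left( \frac{4 e^2 \, \ell(2r)}{n} \right)^{n/2}. \]
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:khintchine} to the self-adjoint matrices $\left( \begin{smallmatrix} 0 & A_j \\ A_j^* & 0 \end{smallmatrix} \right)$. Taking a corner, we find that $T = \sum \gamma_j \otimes A_j$ has norm at most $2\sqrt{n \, \ell(2r)}$. The sum over $S_n$ is the coefficient of $\gamma_1 \cdots \gamma_n$ in $T^n$. It equals $(\tau \otimes \id)\big( (\gamma_1 \cdots \gamma_n)^* T^n \big)$, so its norm is at most $\|T\|^n$. Now use $n! \geq (n/e)^n$.
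\end{proof}

Clifford generators show that the left side can equal $1$ whenever $n \leq 2 \lfloor \log_2 r \rfloor$. The threshold therefore has order exactly $\log r$.

\section{Vanishing theorems and pinched manifolds}

Let $M$ be a closed Riemannian spin manifold of dimension $n \geq 2$. Let $\cS$ be the bundle associated to a real or complex Clifford module, let $D$ be its Dirac operator, and let $\lambda$ be the least absolute value of an eigenvalue of $D$. For a bundle $E$ with a metric connection we write $D_E$ for the twisted operator on $\cS \otimes E$. Our conventions are those of \cite{LM}. We will prove:

\begin{thm}
\label{thm:vanishing}
Suppose that $D_E$ has a nonzero kernel.
\begin{enumerate}
\item If $E$ has rank $r$ and curvature $R$, then
\[ \min_M \scal \leq 4n \sqrt{(n-1) \, \ell(r)} \; \|R\|. \]
\item If $E$ is the $+1$-eigenbundle of a smooth map $u$ from $M$ to the self-adjoint $r \times r$ involutions, with the induced connection, then
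\[ \lambda^2 \leq \ell(r) \, \max_M \Big\| \sum_j (\partial_{e_j} u)^2 \Big\|, \]
where $e_1, \dots, e_n$ is an orthonormal frame.
\end{enumerate}
\end{thm}

Complexification preserves ranks, norms and the nonvanishing of kernels, so in the proofs all bundles are complex. Clifford multiplication by an orthonormal frame then gives operators $\gamma_j = i e_j$ as in Theorem~\ref{thm:khintchine}. The Lichnerowicz formula \cite[\S II.8]{LM} reads
\begin{equation}
\label{eq:lich}
D_E^2 = \nabla^* \nabla + \frac{\scal}{4} + \cR_E, \qquad \cR_E = \frac{1}{2} \sum_{j,k} e_j e_k \otimes R(e_j, e_k).
\end{equation}

\begin{lem}
\label{lem:curvature}
If $E$ has rank $r$, then $\|\cR_E\| \leq n \sqrt{(n-1) \, \ell(r)} \; \|R\|$.
\end{lem}

\begin{proof}
Write $\cR_E = \frac{1}{2} \sum_j (e_j \otimes 1) B_j$, where
\[ B_j = \sum_{k \neq j} e_k \otimes R(e_j, e_k) = - \sum_{k \neq j} \gamma_k \otimes i R(e_j, e_k). \]
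The $n-1$ matrices $iR(e_j, e_k)$ are self-adjoint and have norm at most $\|R\|$. Theorem~\ref{thm:khintchine} gives $\|B_j\| \leq 2 \sqrt{(n-1) \, \ell(r)} \, \|R\|$, and we sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $\psi \neq 0$ satisfy $D_E \psi = 0$. Apply \eqref{eq:lich} to $\psi$ and take the inner product with $\psi$. This gives $\frac{1}{4} \min \scal \leq \|\cR_E\|$, so (1) follows from Lemma~\ref{lem:curvature}.

For (2), regard $\psi$ as a section of $\cS \otimes \CC^r$ with $u\psi = \psi$, and let $D$ act on this bundle componentwise. Since $D_E \psi = \frac{1}{2}(1 + u) D\psi$, we have $u D \psi = - D\psi$. Therefore
\[ 2 D \psi = D(u\psi) - u D\psi = \Big( \sum_j e_j \otimes \partial_{e_j} u \Big) \psi. \]
The left side has $L^2$ norm at least $2 \lambda \|\psi\|$. The matrices $\partial_{e_j} u$ are self-adjoint, so Theorem~\ref{thm:khintchine} bounds the right side at each point. This proves (2).
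\end{proof}

\begin{rem}
The dimension of $M$ does not appear in (2). For the linear Clifford map on $S^{2k}$ we have $r = 2^k$, $\lambda = k$ and $\sum (\partial_{e_j} u)^2 = 2k$. As $k \to \infty$, the ratio of the two sides of (2) tends to $2 \log 2$.
\end{rem}

We now twist by tensor bundles. By a \emph{tensor bundle of degree $j$} we mean the bundle associated to an $SO(n)$-subrepresentation of $(\CC^n)^{\otimes j}$. We write $\hat{A}(M,E) = \int_M \hat{A}(M) \ch(E)$.

\begin{cor}
\label{cor:pinched}
Let $M$ be a closed spin manifold of even dimension $n$ whose sectional curvatures satisfy $|\sec| \leq 1$, and suppose $\scal \geq \delta \, n(n-1)$ with $\delta > 0$. This holds, for example, if $\delta \leq \sec \leq 1$. Then $\hat{A}(M,E) = 0$ for every tensor bundle $E$ of degree
\[ j < \frac{3\delta}{16} \sqrt{\frac{n-1}{\ell(n)}}. \]
In particular $\hat{A}(M, TM \otimes \CC) = 0$ whenever $\delta > \frac{16}{3} \sqrt{\ell(n)/(n-1)}$.
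\end{cor}

\begin{proof}
We first recall why the curvature of $TM$ satisfies $\|R\| \leq 4/3$. The Jacobi operator $J_y = R(\, \cdot \,, y) y$ is symmetric, so $\|J_y\| \leq |y|^2$. Its polarization $J_{y,z} = \frac{1}{4}(J_{y+z} - J_{y-z})$ thus has norm at most one for unit vectors $y, z$. The Bianchi identity gives
\[ R(x,y) z = \tfrac{2}{3} \big( J_{y,z} \, x - J_{x,z} \, y \big), \]
and the bound follows.

The curvature of $(TM \otimes \CC)^{\otimes j}$ is a sum of $j$ terms, one for each factor, and $E$ is a parallel subbundle. Lemma~\ref{lem:curvature}, applied with $r = n$, therefore gives
\[ \|\cR_E\| \leq \frac{4j}{3} \, n \sqrt{(n-1) \, \ell(n)} < \frac{\delta \, n(n-1)}{4}. \]
By \eqref{eq:lich} the operator $D_E$ is invertible, and the index theorem gives $\hat{A}(M,E) = 0$.
\end{proof}

\begin{rem}
Put $V = TM \otimes \CC$. Up to factors depending only on $n$, the Witten genus and the expansion of the elliptic genus at the $\hat{A}$-cusp are
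\[ \hat{A}\Big(M, \bigotimes_{m \geq 1} S_{q^m} V \Big) \quad \text{and} \quad \hat{A}\Big(M, \bigotimes_{m \text{ odd}} \Lambda_{-q^m} V \otimes \bigotimes_{m \text{ even}} S_{q^m} V \Big), \]
with $m$ positive throughout. In both series the coefficient of $q^j$ involves only tensor bundles of degree at most $j$. It therefore vanishes in the range of Corollary~\ref{cor:pinched}.
\end{rem}

\section{Bundles on spheres}

We call a real or complex bundle on $S^n$ \emph{stably nontrivial} if its class in $\widetilde{KO}(S^n)$ or $\widetilde{K}(S^n)$, respectively, is nonzero. Torsion classes are allowed. The following theorem answers the question of the introduction.

\begin{thm}
\label{thm:sphere}
Let $n \geq 2$.
\begin{enumerate}
\item If a stably nontrivial bundle of rank $r$ on $S^n$ has a metric connection with $\|R\| \leq \kappa$, then
\[ r \geq \frac{1}{\sqrt{2}} \exp\left( \frac{n-1}{16 \kappa^2} \right). \]
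\item If $u$ is an $L$-Lipschitz map from $S^n$ to the self-adjoint $r \times r$ involutions, and its $+1$-eigenbundle is stably nontrivial, then
\[ r \geq \frac{1}{\sqrt{2}} \exp\left( \frac{n}{4 L^2} \right). \]
\item For every $\delta > 0$ there is a constant $C$ with the following property. For every even $n$ there is a smooth $C$-Lipschitz map from $S^n$ to the complex self-adjoint involutions of some size $r \leq C e^{\delta n}$, whose $+1$-eigenbundle generates $\widetilde{K}(S^n)$ and has $\|R\| \leq C$.
\end{enumerate}
\end{thm}

\begin{rem}
Stable nontriviality cannot be weakened to nontriviality. The tangent bundle of an even-dimensional sphere is nontrivial, yet it has rank $n$ and $\|R\| = 1$.
\end{rem}

We need two standard lemmas.

\begin{lem}
\label{lem:index}
If $E$ is a stably nontrivial bundle with a metric connection on $S^n$, $n \geq 2$, then $D_E$ has a nonzero kernel for a suitable choice of $\cS$.
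\end{lem}

\begin{proof}
In the complex case $n$ is even, and the index of $D_E$ on the complex spinor bundle is $\int_{S^n} \ch(E)$. This is nonzero because the Chern character is injective on $\widetilde{K}(S^n)$.

In the real case we use the Clifford-linear Dirac operator. By the index theorem \cite[\S III.16]{LM}, the class of $\ker D_E$ in $KO^{-n}(\mathrm{pt})$ is the pushforward of $[E]$. The pushforward vanishes on trivial bundles, since $S^n$ is a spin boundary. On $\widetilde{KO}(S^n)$ it is the suspension isomorphism, up to sign. So the kernel is nonzero.
\end{proof}

\begin{lem}
\label{lem:sign}
Let $H$ be a smooth map to the self-adjoint matrices with $H^2 \geq c^2$, where $c > 0$. Then $\sgn(H) = H |H|^{-1}$ is smooth, and $\| \partial_v \sgn(H) \| \leq \| \partial_v H \| / c$.

Consequently, if $u$ is an $L$-Lipschitz map from $S^n$ to the self-adjoint involutions and $L' > L$, then $u$ is homotopic through such involutions to a smooth $L'$-Lipschitz map. If $u$ is real, so is the homotopy.
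\end{lem}

\begin{proof}
We have $\sgn(H) = \frac{1}{\pi} \, \mathrm{p.v.} \int_{\RR} (H + it)^{-1} \, dt$. Differentiating gives
\[ \| \partial_v \sgn(H) \| = \frac{1}{\pi} \Big\| \int_{\RR} (H + it)^{-1} (\partial_v H) (H + it)^{-1} dt \Big\| \leq \frac{\|\partial_v H\|}{\pi} \int_{\RR} \frac{dt}{c^2 + t^2}, \]
which is the first claim.

For the second, average $u$ over rotations, using a smooth probability density on $SO(n+1)$ concentrated near the identity. The average $H$ is smooth and $L$-Lipschitz, and we can arrange $\|H - u\| \leq \varepsilon < 1$ with $\varepsilon$ as small as we like. Then $\sgn(H)$ is $L/(1 - \varepsilon)$-Lipschitz. Applying $\sgn$ to the segment from $u$ to $H$ gives the homotopy.
\end{proof}

We also use the clutching construction in the following form. A continuous map $g$ from $S^{n-1}$ to $O(r)$ or $U(r)$ defines self-adjoint involutions of size $2r$ on $S^n$ by
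\begin{equation}
\label{eq:clutch}
u_g(\omega \sin\theta, \cos\theta) = \begin{pmatrix} \cos\theta & g(\omega)^* \sin\theta \\ g(\omega) \sin\theta & -\cos\theta \end{pmatrix}, \qquad \omega \in S^{n-1}, \quad 0 \leq \theta \leq \pi.
\end{equation}
The two coordinate projections trivialize the $+1$-eigenbundle over the two hemispheres, and over the equator this bundle is the graph of $g$. So $g$ is its clutching function.

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
By Lemma~\ref{lem:index} we may apply Theorem~\ref{thm:vanishing}. Since $\scal = n(n-1)$, its first part gives $\ell(r) \geq (n-1)/(16\kappa^2)$, which is (1).

For (2), Lemma~\ref{lem:sign} reduces us to smooth $u$. Friedrich's inequality \cite{Friedrich} states that $\lambda^2 \geq \frac{n}{4(n-1)} \min \scal$, so $\lambda \geq n/2$ on $S^n$. The second part of Theorem~\ref{thm:vanishing} now gives $n^2/4 \leq \ell(r) \, n L^2$, which is (2).

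It remains to prove (3). For each even $k$, the group $\pi_{k-1} U(k/2)$ is in the stable range. Choose a smooth map $g_k : S^{k-1} \to U(k/2)$ representing a generator, and put
\[ \phi_k(x) = |x| \begin{pmatrix} 0 & g_k(x/|x|)^* \\ g_k(x/|x|) & 0 \end{pmatrix}, \qquad \phi_k(0) = 0. \]
This is an odd self-adjoint operator on a $\mathbb{Z}/2$-graded space of dimension $k$, and $\phi_k(x)^2 = |x|^2$. It represents a generator of the compactly supported $K$-theory of $\RR^k$. Being homogeneous of degree one and smooth away from the origin, it is Lipschitz, with some constant $L_k \geq 1$.

Fix an even $k$ with $(\log k)/k \leq \delta$, and let $L = \max(L_2, L_4, \dots, L_k)$. Write $n = k_1 + \dots + k_m$, where $k_a = k$ for $a < m$ and $k_m \leq k$ is even and positive. On the graded tensor product, of dimension
\[ r = k_1 \cdots k_m \leq k^{n/k + 1} \leq k e^{\delta n}, \]
consider $\Phi(x) = \sum_a \phi_{k_a}(x_a)$ for $x = (x_1, \dots, x_m) \in \RR^n$. Odd operators on different factors anticommute, so $\Phi(x)^2 = |x|^2$. The class of $\Phi$ is the product of the classes of the $\phi_{k_a}$ \cite{ABS}, and it is a generator by Bott periodicity.

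Let $\epsilon$ be the grading operator, and put $u(x,t) = \Phi(x) + t\epsilon$ for $(x,t) \in S^n$. This has the form \eqref{eq:clutch}, with $g$ the off-diagonal block of $\Phi$, so its $+1$-eigenbundle generates $\widetilde{K}(S^n)$. Anticommutation also gives
\[ \big( u(x,t) - u(x',t') \big)^2 = \sum_a \big( \phi_{k_a}(x_a) - \phi_{k_a}(x'_a) \big)^2 + (t - t')^2. \]
Thus $u$ is $L$-Lipschitz, independently of $n$. By Lemma~\ref{lem:sign} we may replace it by a smooth $2L$-Lipschitz map. The projection $P = (1+u)/2$ is then $L$-Lipschitz, and its image has curvature $R(v,w) = P [\partial_v P, \partial_w P] P$. Hence $\|R\| \leq 2L^2$, and $C = \max(k, 2L^2)$ works.
\end{proof}

\begin{cor}
For even $n$ we have $\Karea_r(S^n) \leq 4\sqrt{\ell(r)/(n-1)}$. For positive integers $r_n$, and $n \to \infty$ through even values,
\[ \liminf \Karea_{r_n}(S^n) > 0 \quad \text{if and only if} \quad \liminf \frac{\log r_n}{n} > 0. \]
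\end{cor}

\begin{proof}
The inequality restates Theorem~\ref{thm:sphere}(1), and it gives one implication. If $r_n \geq e^{2\delta n}$ for large $n$, then the bundles of Theorem~\ref{thm:sphere}(3) eventually have rank at most $r_n$. This gives the other.
\end{proof}

Lastly we extend the exponential size of Clifford modules from linear matrices to matrices of any fixed degree.

\begin{cor}
Let $n \geq 2$, and let $A$ be a real or complex $r \times r$ matrix of polynomials of degree at most $d$ on $\RR^n$. Suppose that $A$ is invertible on $S^{n-1}$ and defines a nonzero element of $\pi_{n-1}(O)$ or $\pi_{n-1}(U)$, respectively. Put $K = \max_{S^{n-1}} \|A\| \cdot \max_{S^{n-1}} \|A^{-1}\|$. Then
\[ r \geq \frac{1}{2\sqrt{2}} \exp\left( \frac{n}{4(1 + d^2 K^2)} \right). \]
In particular, for such a matrix satisfying $A^* A = |x|^{2d}$ the bound holds with $K = 1$.
\end{cor}

\begin{proof}
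On a great circle, $A$ is a trigonometric polynomial of degree at most $d$. Bernstein's inequality gives $\|\partial_v A\| \leq d \max \|A\|$ for unit tangent vectors $v$. Apply Lemma~\ref{lem:sign} to $\left( \begin{smallmatrix} 0 & A^* \\ A & 0 \end{smallmatrix} \right)$. It shows that the polar part $g = A(A^*A)^{-1/2}$, which is homotopic to $A$, is $dK$-Lipschitz.

Away from the poles, the derivative of $u_g$ has norm $1$ along the meridians and at most $dK$ along the parallels. So $u_g$ is $\sqrt{1 + d^2 K^2}$-Lipschitz. It has size $2r$ and its $+1$-eigenbundle is stably nontrivial, so Theorem~\ref{thm:sphere}(2) applies.
\end{proof}

\begin{rem}
The construction in Theorem~\ref{thm:sphere}(3) gives no good bound for $C$ in terms of $\delta$. We do not know whether the rates $\kappa^{-2}$ and $L^{-2}$ in parts (1) and (2) have the correct order as $\kappa$ and $L$ grow.
\end{rem}

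\end{document}
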